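\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Oseledets splitting and localization in waveguides]{Oseledets splitting and Anderson localization at all energies in continuum waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
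We prove that the continuum Anderson model on a cylinder $\R\times D$ has pure point spectrum with exponentially decaying eigenfunctions, at all energies and for every strength of the disorder. This holds for any bounded cross-section, in any dimension, if the single-site law has an absolutely continuous component. On planar strips it also holds for Bernoulli laws. Transfer matrices are replaced by a compact cocycle on a measurable field of solution spaces.
\end{abstract}

\maketitle

\section*{Introduction}

The spectral theory of one-dimensional random media rests on transfer matrices and the Multiplicative Ergodic Theorem (MET). These tools show that arbitrarily weak disorder localizes all states, both on the line \cite{GMP77,KS87,CKM87,DSS02} and on lattice strips \cite{KLS90,MS22}. The same is expected of a wire of positive thickness. But a wire has infinitely many transverse modes and an ill-posed Cauchy problem, so it has no transfer matrices. To our knowledge, localization on the whole spectrum has remained open even for a planar strip; see the survey \cite{Bou23} for the background of this problem.

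Let us describe the model. Let $d\ge2$, let $D\subset\R^{d-1}$ be bounded, open and connected, and write $(x,y)$ for the points of $W=\R\times D$. On $L^2(W)$, with Dirichlet boundary conditions, consider
\begin{equation}\label{model}
H_\omega=-\Delta+V_0+\sum_{n\in\Z}\sum_{j=0}^{N}q_{n,j}\,f_j(x-n,y).
\end{equation}
The functions $V_0,f_0,\dots,f_N$ are real and bounded, $V_0$ is $1$-periodic in $x$, and the $f_j$ vanish for $|x|\ge r$, where $r$ is an integer. We assume that $f:=f_0$ is nonnegative and bounded away from zero on some nonempty open set. The couplings $q_{n,j}$ are independent, and $q_{n,j}$ has a compactly supported law $\nu_j$. We call $H_\omega$ \emph{localized} if its spectrum is pure point and every eigenfunction $u$ satisfies $e^{a|x|}u\in L^2(W)$ for some $a>0$.

Our first main result allows any cross-section.

\begin{theorem}\label{mainA}
If $\nu_0$ has a nonzero absolutely continuous component, then $H_\omega$ is almost surely localized. If $\nu_0$ merely has infinite support, then $H_\omega$ almost surely has no absolutely continuous spectrum.
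\end{theorem}

The second one needs no regularity of the laws. It includes the Bernoulli--Anderson model, in which the couplings take the values $0$ and $1$.

\begin{theorem}\label{mainB}
Let $d=2$ and let $V_0$ depend on $y$ only. If $0\in\supp\nu_j$ for all $j$ and $\nu_0\ne\delta_0$, then $H_\omega$ is almost surely localized.
\end{theorem}

The closest earlier results are of two kinds. Multiscale analysis gives localization near the bottom of the spectrum, see \cite{KlS00,BV11} for waveguides and \cite{CH94,BK05,GK13} for the whole space. Transfer matrices apply to matrix-valued operators on the line, which model a strip by finitely many channels \cite{Bou09,Bou23}. Neither approach covers the whole spectrum of \eqref{model}. Theorem \ref{mainA} extends the theorem of Kotani and Simon \cite{KS87} from the line to waveguides, and Theorem \ref{mainB} is a two-dimensional counterpart of the theorem of Damanik, Sims and Stolz \cite{DSS02}.

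Our starting point is an idea of Ghani Varzaneh and Riedel \cite{GVR19}, who build on their work with Scheutzow \cite{GVRS19}. An evolution which is not defined on a fixed space may still be a compact cocycle on a measurable \emph{field} of Banach spaces. If the base is invertible, this cocycle has an Oseledets splitting, and on the finite-dimensional summands it can be run backwards. We take $x$ as time and a space of solutions on the right half of the waveguide as fibre. The summand with exponent zero then consists of extended solutions on the whole waveguide, and we have to show that it is trivial.

For Theorem \ref{mainA}, we show that such a solution would cross every local perturbation without reflection, even a complex one. The link between zero exponents and absence of reflection is familiar from Kotani theory \cite{KS88}. An amplifying segment followed by an absorbing one then gives a contradiction. For Theorem \ref{mainB}, we use gaps in the transverse spectrum, as in the method of spatial dynamics \cite{Kir82}, together with Ledrappier's invariance principle \cite{Led86}. This reduces the problem to scattering by one impurity. The role of a single impurity is taken from \cite{DSS02}, and the use of Zariski closures from \cite{GM89}.

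Our third ingredient passes from fixed energies to the spectrum. Informally it reads as follows; the precise statement is Theorem \ref{loc}.

\begin{theorem}
The spectrum of $H_\omega$ is almost surely pure point on the set of those energies $E$ for which $H_\omega-E$ almost surely has a tempered exponential dichotomy.
\end{theorem}

The proof uses good and bad boxes in the tradition of \cite{FS83}, but no Wegner estimate. Unlike the transfer matrix proofs \cite{JZ19,MS22}, it uses no large deviation estimate either.

Section \ref{sec1} constructs the field and its splitting. Section \ref{sec2} rules out zero exponents, and Section \ref{sec3} deduces localization.

\subsection*{Notation}
\begin{itemize}
\item We set $\omega_n=(q_{n,0},\dots,q_{n,N})$ and $\Omega=(\prod_j\supp\nu_j)^\Z$, with product measure $\P$ and shift $(\theta\omega)_n=\omega_{n+1}$. With $(Uu)(x,y)=u(x+1,y)$ we have $H_{\theta\omega}U=UH_\omega$. The potentials are uniformly bounded and all $H_\omega$ have the same domain $\mathcal D$. We often drop $\omega$.

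\item For $\Lambda\subset\R$, $\chi_\Lambda$ is the indicator of $\Lambda\times D$. We put $\chi_n=\chi_{(n,n+1)}$ and $\|u\|_n=\|\chi_nu\|_{L^2}$. Growth and decay always refer to $\|u\|_n$. The space $L^2_c$ consists of the $L^2$ functions with bounded support. The pairing $(u,v)=\int uv$ is \emph{bilinear}, and $\langle u,v\rangle=(\bar u,v)$.

\item A \emph{cut-off} is a smooth function of $x$ with compactly supported derivative. We fix a cut-off $\eta$ with $\eta=0$ on $(-\infty,\frac13]$ and $\eta=1$ on $[\frac23,\infty)$.

\item Let $w$ be a bounded complex potential. A \emph{solution} of $(H+w-E)u=g$ on an open interval $\Lambda$ is a weak solution on $\Lambda\times D$ with $\zeta u\in H^1_0(W)$ for all $\zeta\in C_c^\infty(\Lambda)$. Unless stated otherwise, $w=g=0$. We use Caccioppoli's inequality $\|\zeta u\|_{H^1}\le C(\|\chi_\Lambda u\|+\|\chi_\Lambda g\|)$ and Rellich's theorem without comment. We also use \emph{unique continuation}: if $|\Delta u|\le C|u|$ on a connected open set and $u$ vanishes on a ball, then $u=0$.

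\item The \emph{flux} of $u$ is $\Phi(u;x)=\Im\int_D\bar u\,\partial_xu\,dy$. If $(H+w-E)u=0$ with $E$ real, testing with $\zeta\bar u$ gives
\begin{equation}\label{flux}
\partial_x\Phi(u;x)=\int_D\Im w\,|u|^2\,dy .
\end{equation}

\item Since the Dirichlet heat kernel is dominated by the free one, we have for a large constant $c$ and any integer $k>d/4$
\begin{equation}\label{HS}
\sup_{n,\omega}\|\chi_n(H_\omega+c)^{-k}\|_{\rm HS}<\infty .
\end{equation}
\end{itemize}

\section{Oseledets splitting on fields of solution spaces}\label{sec1}

Throughout this section $E\in\R$ is fixed. A boundary condition at $+\infty$ is encoded by a right inverse of $H_\omega-E$. Two choices will be made in Section \ref{sec2}.

\begin{assumption}\label{ass}
For $\omega$ in a $\theta$-invariant set of full measure, there are linear maps $G_\omega$ on $L^2_c$ with $G_{\theta\omega}U=UG_\omega$. The operators $\chi_nG_\omega\chi_m$ are bounded and strongly measurable, and:
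\begin{itemize}
\item[(i)] $u=G_\omega g$ solves $(H_\omega-E)u=g$ on $\R$;
\item[(ii)] $\zeta G_\omega g=G_\omega(\zeta g+[H,\zeta]G_\omega g)$ for every cut-off $\zeta$;
\item[(iii)] $\log^+\|\chi_1G_\omega\chi_0\|\in L^1(\Omega)$.
\end{itemize}
\end{assumption}

\begin{definition}
Let $X_\omega$ be the space of solutions $u$ on $(0,\infty)$ with $\|u\|_0<\infty$ and $\eta u=G_\omega[H,\eta]u$, normed by $\|\cdot\|_0$. Let $\psi_\omega u$ be the restriction of $Uu$ to $(0,\infty)$, and $\psi^n_\omega=\psi_{\theta^{n-1}\omega}\cdots\psi_\omega$.
\end{definition}

\begin{lemma}\label{field}
If $g\in L^2_c$ is supported in $\{x\le0\}$, then $G_\omega g$ restricts to an element of $X_\omega$. The spaces $X_\omega$ form a measurable field of Hilbert spaces, and $\psi_\omega\colon X_\omega\to X_{\theta\omega}$ is a compact cocycle with $\|\psi^n_\omega\|\le C\|\chi_nG_\omega\chi_0\|$ for $n\ge1$.
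\end{lemma}

\begin{proof}
The first claim is (ii) with $\zeta=\eta$. For $u\in X_\omega$, the function $[H,\eta]u$ is supported in $\{0<x<1\}$ and has norm at most $C\|u\|_0$, and $u=G[H,\eta]u$ on $\{x>\frac23\}$. This gives $\psi_\omega u\in X_{\theta\omega}$ and the norm bound. It also gives compactness, because $\|u\|_0$ controls $u$ on $(0,3)$. Finally, it shows that $u\mapsto\chi_0u$ identifies $X_\omega$ with a closed subspace of $L^2((0,1)\times D)$.

Being a solution on $(0,1)$, and then satisfying $\eta u=G[H,\eta]u$ on $\{x<1\}$, amount to the vanishing of countably many bounded, strongly measurable operators. So the orthogonal projection onto $X_\omega$ is strongly measurable. Applied to a countable dense set, it gives measurable sections which are dense in every fibre. As $\psi$ maps measurable sections to measurable sections, all measurability hypotheses of \cite{GVR19} hold.
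\end{proof}

\begin{proposition}\label{split}
Almost surely there is an equivariant splitting $X_\omega=X^u_\omega\oplus X^0_\omega\oplus X^s_\omega$ into closed subspaces, with projections $\Pi^u,\Pi^0,\Pi^s$, such that:
\begin{itemize}
\item[(i)] $X^u$ and $X^0$ have constant finite dimension, and $\psi$ is bijective on them. In particular, their elements extend to solutions on $\R$.
\item[(ii)] There is a constant $a>0$ such that for all $\eps>0$, $k\in\Z$ and $n\ge0$,
\begin{equation}\label{temp}
\|\psi^n_{\theta^k\omega}\Pi^s\|+\|\psi^{-n}_{\theta^k\omega}\Pi^u\|\le C_\eps(\omega)e^{\eps|k|-an}.
\end{equation}
\item[(iii)] For $0\ne u\in X^0_\omega$, $\frac1n\log\|u\|_n\to0$ as $n\to\pm\infty$. The function $\log|\det(\psi_\omega|X^0_\omega)|$ is integrable with mean zero.
\end{itemize}
\end{proposition}

\begin{proof}
We apply the semi-invertible MET of \cite[Section 1]{GVR19}; see \cite{GTQ14} for a fixed space. For a compact cocycle with $\log^+\|\psi\|\in L^1$ over an invertible ergodic base, it states the following. The exponents $\lambda_1>\lambda_2>\cdots$ can accumulate only at $-\infty$. For finite $\lambda_i$ there is an equivariant splitting $H^1\oplus\dots\oplus H^i\oplus F^{i+1}$, whose projections grow subexponentially along orbits in both directions. The $H^j$ are finite-dimensional and $\psi$ is bijective on them. Vectors in $H^j$ grow at rate $\lambda_j$ forwards and $-\lambda_j$ backwards, volumes in $H^j$ grow at rate $\lambda_j\dim H^j$, and $\|\psi^n|F^{i+1}\|$ grows at rate $\lambda_{i+1}$.

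Group the summands by the sign of the exponent. On $X^u$ and on $X^0$, the function $\log|\det\psi|$ has integrable positive part and a finite Birkhoff limit, so it is integrable. This gives (i) and (iii), and shows that $\log^+\|\psi^{-1}|X^u\|$ is integrable.

For small $a$, the function $h=\log\sup_{n\ge0}e^{an}\|\psi^n|X^s\|$ is finite and $h-h\circ\theta\le a+\log^+\|\psi\|$. By Birkhoff's theorem and recurrence, a coboundary with integrable positive part is integrable with mean zero. Hence $h(\theta^k\omega)=o(|k|)$. The same argument applies to $\psi^{-1}|X^u$, and (ii) follows.
\end{proof}

Next, we formulate exponential dichotomy in a way that is local and does not refer to $G$.

\begin{definition}\label{reg}
For $a>0$, a bounded interval $\Lambda$ and $z\in\C$, set
\[
\sigma_\Lambda(z)=\inf\frac{\|e^{\rho}(H_\omega-z)\varphi\|}{\|e^\rho\varphi\|},
\]
where $\varphi\in\mathcal D\setminus\{0\}$ is supported in $\Lambda\times D$ and $\rho$ runs over the real $a$-Lipschitz functions of $x$. Let $\mathcal E_a$ be the Borel set of energies $E$ with $\liminf_{L\to\infty}L^{-1}\log\sigma_{[-L,L]}(E)\ge0$ almost surely. The elements of $\mathcal E=\bigcup_{a>0}\mathcal E_a$ are called \emph{regular}.
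\end{definition}

Note that $\sigma_\Lambda$ is $1$-Lipschitz in $z$, decreases in $\Lambda$, and depends only on the potential in $\Lambda\times D$. Suppose that $\Lambda$ has integer endpoints and $(H-z)u=0$ on $\Lambda$. Cutting $u$ off in the two end cells and taking $\rho=-a|x-n|$, we get for every other cell $n$ of $\Lambda$
\begin{equation}\label{int}
\|u\|_n\le C\sigma_\Lambda(z)^{-1}e^{-a\dist(n,\partial\Lambda)}\|\chi_\Lambda u\|.
\end{equation}
The definition of $\sigma_\Lambda$ and this estimate also apply to complex potentials.

\begin{theorem}\label{dich}
Suppose that Assumption \ref{ass} holds and $X^0=\{0\}$. Suppose also that for some $a>0$ and all $\eps>0$, almost surely
\begin{equation}\label{left}
\|\chi_nG_\omega\chi_m\|\le C_\eps(\omega)e^{\eps|m|-a(m-n)}\qquad\text{for }n\le m+1.
\end{equation}
Then $E$ is regular.
\end{theorem}

\begin{proof}
We may take the same $a$ in \eqref{temp} and \eqref{left}. Let $g=\chi_mg$. Up to translation, $Gg$ restricts on $(m+1,\infty)$ to an element of $X_{\theta^{m+1}\omega}$. Let $v$ be its component in $X^u$, extended to a solution on $\R$, and put $\tilde u=Gg-v$. Then $(H-E)\tilde u=g$. On $(m+1,\infty)$, $\tilde u$ is the component in $X^s$. To the left, both $Gg$ and $v$ decay. Thus $\|\tilde u\|_n\le C_\eps(\omega)e^{\eps|m|-a|n-m|}\|g\|$ for all $n$.

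For $\varphi\in\mathcal D\cap L^2_c$ we have $(\varphi,g)=((H-E)\varphi,\tilde u)$, and therefore
\[
\|\varphi\|_m\le C_\eps(\omega)e^{\eps|m|}\sum_ne^{-a|n-m|}\|(H-E)\varphi\|_n .
\]
Young's inequality shows that $E\in\mathcal E_{a/2}$.
\end{proof}

\section{Absence of zero exponents}\label{sec2}

\subsection{Arbitrary cross-sections}

In this subsection $\supp\nu_0$ is infinite, and $G$ is the outgoing resolvent.

\begin{lemma}\label{bv}
For Lebesgue almost every $E$, the limit $G_\omega=\lim_{\eps\downarrow0}(H_\omega-E-i\eps)^{-1}$ exists almost surely, in the sense that all blocks $\chi_n(\cdot)\chi_m$ converge in norm. It satisfies Assumption \ref{ass}, and:
\begin{itemize}
\item[(i)] $(Gg,h)=(g,Gh)$, and $Gg$ has nonnegative flux to the right of $\supp g$;
\item[(ii)] $\|\chi_nG_\omega\chi_m\|\le C(\omega)(1+n^2)^2(1+m^2)^2$ almost surely;
\item[(iii)] $\liminf_{n\to\infty}\E\|\chi_nG\chi_0\|^{1/2}<\infty$.
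\end{itemize}
\end{lemma}

\begin{proof}
We use the following fact \cite[Section 3]{AENSS06}. If $H$ is self-adjoint and $S,T$ are Hilbert--Schmidt, then $S(H-E-i\eps)^{-1}T$ converges in Hilbert--Schmidt norm for almost every $E$. Moreover, the norm of the limit exceeds $t$ on a set of measure at most $C\|S\|_{\rm HS}\|T\|_{\rm HS}/t$. With $R=(H+c)^{-1}$,
\[
(H-z)^{-1}=\sum_{0\le j<2k}(z+c)^jR^{j+1}+(z+c)^{2k}R^k(H-z)^{-1}R^k .
\]
By \eqref{HS} and Fubini's theorem the limits exist, and $\int_I\E\|\chi_nG\chi_m\|^{1/2}dE\le C_I$ for bounded $I$, uniformly in $n,m$. Summation against $(1+n^2)^{-1}(1+m^2)^{-1}$ gives (ii) and Assumption \ref{ass}(iii). Fatou's lemma gives (iii). The symmetry and the identities in Assumption \ref{ass} hold for nonreal energies and pass to the limit. To the right of $\supp g$, the flux of $(H-E-i\eps)^{-1}g$ is integrable and, by \eqref{flux}, nonincreasing. Hence it is nonnegative.
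\end{proof}

Put $F_-=\sum_{n<0}f(x-n,y)$, $F_+=\sum_{n\ge0}f(x-n,y)$ and $K_\omega=H_\omega+i(F_--F_+)$.

\begin{lemma}\label{gain}
For every $\omega$, the operator $K_\omega-E$ is invertible for all real $E$ outside a countable set.
\end{lemma}

\begin{proof}
Fix $E\in\R$ and let $F=F_-+F_+$. We first claim that
\begin{equation}\label{obs}
\|\varphi\|\le C\big(\|(H-E)\varphi\|+\|F^{1/2}\varphi\|\big),\qquad\varphi\in\mathcal D.
\end{equation}
Otherwise, for every $\eps>0$ there is a unit vector $\varphi$ such that the numbers
$c_m=\|\varphi\|_m^2+\eps^{-2}(\|(H-E)\varphi\|_m^2+\|F^{1/2}\varphi\|_m^2)$
have sum at most $2$. Summing over $n$, we see that $\sum_m2^{-|n-m|}c_m\le6\|\varphi\|_n^2$ for some $n$. Translate this cell to the origin, normalize $\|\varphi\|_0=1$, and let $\eps\to0$. Along a subsequence, the potentials converge weak-$*$ and the functions converge in $L^2_{\rm loc}$. The limit is a nonzero solution for a bounded potential, and it vanishes where $F>0$. This contradicts unique continuation.

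Since $\|F^{1/2}\varphi\|^2=|\Im\langle\varphi,(H\pm iF-E)\varphi\rangle|$, \eqref{obs} implies $\|\varphi\|\le C\|(H\pm iF-E)\varphi\|$. Now $K=H+iF$ on $\{x<-r\}$ and $K=H-iF$ on $\{x>r\}$. A partition of unity therefore gives
\[
\|\varphi\|\le C(\|(K-E)\varphi\|+\|\chi_\Lambda\varphi\|)
\]
with $\Lambda$ bounded. So $K-E$ is semi-Fredholm for every real $E$. It is invertible for very negative $E$. By the analytic Fredholm theorem \cite[IV.5]{Kat95}, the real spectrum of $K$ is discrete.
\end{proof}

Fix $E$ as in Lemma \ref{bv}. By Lemma \ref{field} and Lemma \ref{bv}(iii), $\E\|\psi^{n}\|^{1/2}$ is bounded along a sequence $n=n_k\to\infty$. In particular $X^u=\{0\}$.

For $s\in\C^{2R+1}$ let $w=w_s=\sum_{|n|\le R}s_nf(x-n,y)$ and $\Lambda=(-R-r,R+r)$. We call $s$ \emph{admissible} if $I+\chi_\Lambda Gw$ is invertible on $L^2(\Lambda\times D)$; note that $\chi_\Lambda Gw$ is compact. In that case, for $u\in X^0_\omega$ there is a unique $u^s$ with
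\begin{equation}\label{LS}
u^s=u-Gwu^s,
\end{equation}
and it solves $(H+w-E)u^s=0$. The next lemma says that there is no reflected wave.

\begin{lemma}\label{norefl}
Almost surely, $u^s-u$ decays exponentially at $-\infty$ for all $u\in X^0_\omega$, all $R$ and all admissible $s$.
\end{lemma}

\begin{proof}
Let $p=\dim X^0>0$ and fix $R$.

\emph{Step 1: backward bounds.} Put $b_n=\|\psi^{-n}|X^0\|$ and $J_n=|\det(\psi^n|X^0)|$. Proposition \ref{split}(iii) gives $\E\log J_n=0$, so $\E\log^-J_n=\E\log^+J_n\le p\,\E\log^+\|\psi^n\|$. Since $b_n\circ\theta^n\le\|\psi^n\|^{p-1}/J_n$, the expectations $\E\log^+b_{n_k}$ are bounded. Hence $(b_{n_k})$ is tight.

\emph{Step 2: real perturbations.} Let $\omega'$ arise from $\omega$ by resampling $q_{n,0}$ for $|n|\le R$. Put $G'=G_{\omega'}$ and $s_n=q'_{n,0}-q_{n,0}$. The map $\omega\mapsto\chi_0G_\omega\chi_0$ is measurable with values in the separable space of compact operators. So it can be approximated in probability by functions of finitely many coordinates. Both $\theta^{-n}\omega$ and $\theta^{-n}\omega'$ have law $\P$, and for large $n$ they agree on any given finite set of coordinates. It follows that
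\begin{equation}\label{infl}
\|\chi_{-n}(G-G')\chi_{-n}\|\to0\quad\text{in probability.}
\end{equation}
The resolvent identity $G-G'=GwG'=G'wG$ shows that $s$ is admissible and $u^s=u-G'wu$.

Let $u,v\in X^0_\omega$ and put $g=[H,\eta(\cdot+n)]u$, $h=[H,\eta(\cdot+n)]v$. The backward orbits of $u$ and $v$ lie in the fibres, so $Gg=u$ and $Gh=v$ on $\{x>-n+1\}$. For large $n$ this gives $G'g=u^s$ on $\Lambda$, and
\[
\beta(s):=(v,wu^s)=(h,GwG'g)=(h,(G-G')g).
\]
Thus $|\beta(s)|\le Cb_n^2\|\chi_{-n}(G-G')\chi_{-n}\|\,\|u\|_0\|v\|_0$. The left side does not depend on $n$. By Step 1 and \eqref{infl}, almost surely $\beta(s)=0$ for all $u,v$.

\emph{Step 3: complex perturbations.} Fix a typical $\omega$ and a large polydisc. The operator $T_s=\chi_\Lambda Gw_s$ is compact and linear in $s$. Choose a finite rank projection $P$ with $\|(I-P)T_s\|\le\frac12$ on the polydisc. Factoring out $I+(I-P)T_s$ and using Cramer's rule, we can write $\beta=\beta_1/\beta_2$, where $\beta_1,\beta_2$ are holomorphic and $\beta_2(s)\ne0$ exactly for admissible $s$. By Step 2 and continuity, $\beta_1$ vanishes on $\prod_n(\supp\nu_0-q_{n,0})$. This is a product of infinite compact sets, so $\beta_1\equiv0$. Hence $(v,wu^s)=0$ for all admissible $s$ and all $v\in X^0_\omega$.

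\emph{Step 4: decay.} Let $g=\chi_{-n-1}g$ with $n$ large. By symmetry, $(g,u-u^s)=(Gg,wu^s)$. Up to translation, $Gg$ restricts on $(-n,\infty)$ to an element of $X_{\theta^{-n}\omega}$ of norm at most $e^{o(n)}\|g\|$. Its component in $X^0$ contributes nothing, by Step 3. Its component in $X^s$ has norm at most $e^{-an/2}\|g\|$ on $\Lambda$, by \eqref{temp}.
\end{proof}

\begin{theorem}\label{ae}
If $\supp\nu_0$ is infinite, then Lebesgue almost every energy is regular.
\end{theorem}

\begin{proof}
By Lemma \ref{gain} and Fubini's theorem, we may assume that $K_\omega-E$ is almost surely invertible. Fix a typical $\omega$ and let $u\in X^0_\omega$. We show that $u=0$.

Take $s_n=it$ for $-R\le n<0$ and $s_n=-it$ for $0\le n\le R$. This is admissible for $t$ outside a discrete set, so we can choose real $t=t_R\to1$. Write $u_R=u^s$ and $\gamma_R=\|\chi_{(-r-2,r+2)}u_R\|$.

Far to the right, $u_R=G([H,\eta]u-wu_R)$ has nonnegative flux. Far to the left, $u_R$ has the same flux as $u$, because $u$ grows subexponentially and $u_R-u$ decays exponentially. The flux of $u$ is constant, and nonnegative by Lemma \ref{bv}(i). On $\{x<-r\}$ we have $\Im w=|w|$, and on $\{x>r\}$ we have $\Im w=-|w|$. So \eqref{flux} gives, for $\xi\in(r,r+1)$,
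\[
\int_{|x|>\xi}|w||u_R|^2\le\Phi(u_R;-\xi)+\Phi(u_R;\xi).
\]
Averaging over $\xi$, we obtain $\|wu_R\|\le C\gamma_R$. By \eqref{LS} and Lemma \ref{bv}(ii),
\begin{equation}\label{apriori}
\|\chi_{(-R,R)}(u_R-u)\|\le e^{o(R)}\gamma_R,\qquad\|\chi_{(-R,R)}u_R\|\le e^{o(R)}(1+\gamma_R).
\end{equation}

On $(-R+r,R-r)$, $u_R$ is annihilated by $H+it_R(F_--F_+)-E$. For large $R$ these operators have uniformly bounded inverses. This persists after conjugation by $e^\rho$ if $\rho'$ and $\rho''$ are small (the Combes--Thomas argument). A Lipschitz weight with small constant differs from such a $\rho$ by a bounded function. So \eqref{int} applies with $\sigma$ bounded below, and gives
\[
\gamma_R\le e^{-aR+o(R)}(1+\gamma_R)
\]
for some $a>0$. Thus $\gamma_R$ is exponentially small. By \eqref{apriori}, $\|u\|_0\le e^{o(R)}\gamma_R\to0$.

Hence $X=X^s$. By Lemma \ref{field}, \eqref{temp} and Lemma \ref{bv}(ii), $\|\chi_nG\chi_m\|\le C_\eps(\omega)e^{\eps|m|-a(n-m)}$ for $n\ge m$. By the symmetry of $G$, this implies \eqref{left} with $a/2$ in place of $a$. Theorem \ref{dich} concludes the proof.
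\end{proof}

\subsection{Planar strips}

Singular laws require a much smaller exceptional set of energies. In this subsection we make the assumptions of Theorem \ref{mainB}, and we fix $q\in\supp\nu_0\setminus\{0\}$.

Let $\mu_1<\mu_2<\cdots$ be the Dirichlet eigenvalues of $-\partial_y^2+V_0$ on the interval $D$, with real orthonormal eigenfunctions $\phi_j$. The gaps $\mu_{j+1}-\mu_j$ tend to infinity. Given $E$, choose $J$ so large that $\mu_J>E+|E-\mu_1|$ and $\frac14(\mu_{J+1}-\mu_J)$ bounds the random part of the potential. Define $\tau>0$ by $\tau^2+E=\frac12(\mu_J+\mu_{J+1})$.

\begin{lemma}\label{weight}
For every $\omega$, $H_\omega-E$ has inverses $G^\pm_\omega$ on the spaces $e^{\pm\tau x}L^2$, and $\|\chi_nG^\pm\chi_m\|\le Ce^{\pm\tau(n-m)}$. The family $G=G^+$ satisfies Assumption \ref{ass} and \eqref{left}, and $X_\omega$ consists of all solutions on $(0,\infty)$ which lie in $e^{\tau x}L^2$. Every solution on $\R$ which lies in $e^{\tau|x|}L^2$ satisfies
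\begin{equation}\label{growth}
\|u\|_n\le Ce^{\tau|n|}\|u\|_0 .
\end{equation}
The constants do not depend on $\omega$.
\end{lemma}

\begin{proof}
Without the random part, $e^{\mp\tau x}(H-E)e^{\pm\tau x}$ acts on the $j$-th mode as the Fourier multiplier $\xi^2\mp2i\tau\xi+d_j$, where $d_j=\mu_j-E-\tau^2$. Its squared modulus is
\[
\xi^4+2(\mu_j-E+\tau^2)\xi^2+d_j^2\ge\tfrac14(\mu_{J+1}-\mu_J)^2 .
\]
A Neumann series gives $G^\pm$. By uniqueness in the weighted spaces, Assumption \ref{ass}(ii) holds, and $\eta u=G^+[H,\eta]u$ for solutions on $(0,\infty)$ in $e^{\tau x}L^2$. Likewise $(1-\eta)u=-G^-[H,\eta]u$ for solutions on $(-\infty,1)$ in $e^{-\tau x}L^2$. These two identities give \eqref{growth}.
\end{proof}

From now on $X_\omega$ is defined by $G^+$. It depends only on $(\omega_n)_{n\ge-r}$. The mirror construction, with $G^-$, gives a cocycle of solutions on $(-\infty,0)$ over $\theta^{-1}$.

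Let $E\notin\{\mu_j\}$. Mode $j$ is \emph{open} if $\mu_j<E$ and \emph{closed} otherwise. Put $\kappa_j=\sqrt{\mu_j-E}$ for closed modes, and $\kappa_j=-ik_j$ with $k_j=\sqrt{E-\mu_j}$ for open modes. Note that $\kappa_J<\tau<\kappa_{J+1}$. On an interval where the random potential vanishes, solutions have the form
\[
u=\sum_j(a_je^{-\kappa_jx}+b_je^{\kappa_jx})\phi_j,
\]
with flux
\begin{equation}\label{modeflux}
\Phi=\sum_{j\text{ open}}k_j(|a_j|^2-|b_j|^2)+2\sum_{j\text{ closed}}\kappa_j\Im(\bar a_jb_j).
\end{equation}
Consider the operator $H_*=-\Delta+V_0+qf$ with a single impurity. For a solution of $H_*u=Eu$, let $a_j^-,b_j^-$ be its coefficients on $\{x<-r\}$ and $a^+_j,b^+_j$ those on $\{x>r\}$.

\begin{lemma}\label{imp}
Let $\mathcal A,\mathcal B$ be finite sets of modes. For all real $E$ outside a countable set, $H_*u=Eu$ has no nonzero solution with
\[
b_j^-=0\ (j\in\mathcal A),\quad a_j^-=0\ (j\notin\mathcal A),\quad a_j^+=0\ (j\in\mathcal B),\quad b_j^+=0\ (j\notin\mathcal B).
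\]
\end{lemma}

\begin{proof}
Write $a_j=a_j^-$, $b_j=b_j^+$ and $u_0=\sum_{\mathcal A}a_je^{-\kappa_jx}\phi_j+\sum_{\mathcal B}b_je^{\kappa_jx}\phi_j$. Let $G_0$ act on the $j$-th mode by the kernel $e^{-\kappa_j|x-x'|}/(2\kappa_j)$. Variation of constants gives $u=u_0-qG_0fu$. With $h=f^{1/2}u$, the conditions become
\begin{gather*}
h+qf^{1/2}G_0f^{1/2}h=f^{1/2}u_0,\\
q(e^{-\kappa_jx}\phi_j,f^{1/2}h)=2\kappa_jb_j\quad(j\in\mathcal A),\qquad
q(e^{\kappa_jx}\phi_j,f^{1/2}h)=2\kappa_ja_j\quad(j\in\mathcal B).
\end{gather*}
This is a homogeneous system of the form identity plus compact for $(h,a,b)\in L^2\times\C^{\mathcal A}\times\C^{\mathcal B}$. It depends holomorphically on $E$ in the connected set $\C\setminus\bigcup_j(\mu_j-i[0,\infty))$. By the analytic Fredholm theorem, it suffices to show that it has only the zero solution for very negative $E$.

There the system is real, so we may consider a real solution. Multiplying the scalar equations by $a_j$ and $b_j$ and adding, we get $q(f^{1/2}u_0,h)=4\sum\kappa_ja_jb_j$. Since $\|G_0\|\to0$ as $E\to-\infty$, it follows that
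\begin{equation}\label{small}
|q|\,\|f^{1/2}u_0\|^2\le8\sum\kappa_j|a_jb_j| .
\end{equation}
The products $a_jb_j$ are unchanged by a translation in $x$. So we may assume that $f\ge c>0$ on $(-2\delta,2\delta)\times D'$ for some interval $D'$. The $\phi_j$ solve an ordinary differential equation with distinct eigenvalues, so they are linearly independent on $D'$. Comparing the values at $x$ and $-x$ for $\delta<x<2\delta$, we find
\[
\|f^{1/2}u_0\|^2\ge c'\sum\sinh^2(\kappa_j\delta)(a_j^2+b_j^2),
\]
with $c'>0$ independent of $E$. For very negative $E$, \eqref{small} forces $a=b=0$, and then $h=0$.
\end{proof}

In contrast, a zero exponent produces solutions with fixed behaviour at both ends, whatever the potential in between.

\begin{lemma}\label{inv}
Suppose $X^0\ne\{0\}$. Then there are configurations $\alpha=(\alpha_n)_{n\le r}$ and $\beta=(\beta_n)_{n\ge-r}$, a space $\mathcal Y$ of solutions on $(-\infty,0)$ for $\alpha$, and finitely many spaces $\mathcal Z_i$ of solutions on $(0,\infty)$ for $\beta$, such that:
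\begin{itemize}
\item[(i)] Each of these spaces consists of solutions with subexponential growth and nonnegative flux, and contains all exponentially decaying solutions.
\item[(ii)] Let $p>2r$, and let $\omega\in\Omega$ satisfy $(\omega_n)_{n\le r}=\alpha$ and $(\omega_{p+n})_{n\ge-r}=\beta$. Then there is a nonzero solution $u$ on $\R$ with $u|_{(-\infty,0)}\in\mathcal Y$ and $(U^pu)|_{(0,\infty)}\in\mathcal Z_i$ for some $i$.
\end{itemize}
\end{lemma}

\begin{proof}
If a solution on $\R$ grows subexponentially in both directions, its translates form a two-sided orbit of $\psi$. By \eqref{temp}, its components in $X^u$ and $X^s$ vanish. So $X^0_\omega$ is exactly the space of these solutions, and the mirror cocycle has the same central space.

We work with real solutions for the moment. Let $Q^+_\omega=(X^0_\omega\oplus X^s_\omega)/X^s_\omega$. This is the space of subexponential solutions on $(0,\infty)$ modulo exponentially decaying ones, so it depends only on $(\omega_n)_{n\ge-r}$. Its mirror image $Q^-_\omega$ depends only on $(\omega_n)_{n\le r}$. Restriction gives isomorphisms $X^0_\omega\to Q^\pm_\omega$, hence an isomorphism $T_\omega\colon Q^-_\omega\to Q^+_\omega$. The Wronskian $\int_D(u\partial_xv-v\partial_xu)\,dy$ is constant in $x$. It therefore descends to $Q^\pm_\omega$ and is preserved by $T_\omega$. The same holds for the flux on the complexifications.

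We use Ledrappier's theorem (\cite{Led86}, see also \cite{AV10}) in the following form. Let $A\colon\Omega\to GL_k(\R)$ depend only on $(\omega_n)_{n\ge-r}$, with $\log\|A^{\pm1}\|\in L^1$ and all exponents equal. Then every measurable $A$-equivariant family of probability measures on projective space depends, almost surely, only on $(\omega_n)_{n\ge-r}$.

In a measurable orthonormal basis, this applies to the cocycle induced on $Q^+$. Indeed, its norm is bounded. Its exponents and the growth rate of its determinant vanish by Proposition \ref{split}, since $\Pi^0$ grows subexponentially. So its log-determinant is integrable, and hence so is the log-norm of its inverse. The same applies to $Q^-$. Choose an equivariant family of probability measures on the projective spaces of $X^0_\omega$; one exists by the Krylov--Bogolyubov argument. Its images $\pi^+$ in $Q^+$ and $\pi^-$ in $Q^-$ then depend only on $(\omega_n)_{n\ge-r}$ and $(\omega_n)_{n\le r}$, respectively.

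By Fubini's theorem we can fix $(\alpha,\beta)$ with the following property. For every $p>2r$ and almost every choice of the coordinates in between, $T_\omega$ followed by translation is a flux preserving isomorphism $Q^-(\alpha)\to Q^+(\beta)$ which maps $\pi^-(\alpha)$ to $\pi^+(\beta)$. Let $\mathcal T$ be the set of these maps. The group $\Gamma$ generated by $\mathcal T^{-1}\mathcal T$ preserves $\pi^-(\alpha)$ and the flux.

We now follow Furstenberg \cite{Fur63}. Among the subspaces of positive mass, take those of least dimension, and among these, those of largest mass. There are finitely many. So a subgroup $\Gamma_0$ of finite index preserves one of them, say $L$. No proper subspace of $L$ has positive mass. Hence $\Gamma_0$ has relatively compact image in $PGL(L)$, and acts on $L$ by similarities of some inner product.

If the flux vanishes on $L_\C$, put $M=L_\C$. Otherwise the similarities are isometries, since they preserve a nonzero Hermitian form. In that case let $M\subset L_\C$ be the positive spectral subspace of the flux. It is nonzero because complex conjugation reverses the flux. In both cases $M\neq\{0\}$ is $\Gamma_0$-invariant and has nonnegative flux. Consequently, $\{TM:T\in\mathcal T\}$ is a finite set $\{M_i\}$. Let $\mathcal Y$ and $\mathcal Z_i$ be the preimages of $M$ and $M_i$ under the quotient maps.

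Then (i) holds, and (ii) holds for almost every choice of the coordinates in between. Any other choice in the support is a limit of such choices. Normalize the corresponding solutions by $\|u\|_0=1$. By \eqref{growth}, a subsequence converges locally to a nonzero solution. The spaces $\mathcal Y$ and $\mathcal Z_i$ are closed in their fibres, so (ii) passes to the limit.
\end{proof}

\begin{theorem}\label{count}
Under the assumptions of Theorem \ref{mainB}, all but countably many energies are regular.
\end{theorem}

\begin{proof}
We discard the thresholds $\mu_j$, the exceptional sets of Lemma \ref{imp} for all $\mathcal A,\mathcal B$, and the energies at which $2\pi$ and the $k_j$ are rationally dependent. The last set is countable, because a nontrivial integer combination of the functions $\sqrt{E-\mu_j}$ is analytic and nonconstant. By Theorem \ref{dich}, it suffices to derive a contradiction from $X^0\ne\{0\}$. We use the objects of Lemma \ref{inv}.

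\emph{Step 1: reduction to one impurity.} We call $(a_j,b_j)_{j\le J}\in\C^{2J}$ the \emph{coefficient vector} of a solution on an interval without random potential. The translation $U$ acts on it by $P=\operatorname{diag}(e^{-\kappa_j},e^{\kappa_j})$. Consider the configuration $\alpha0^\infty$, that is, $\alpha$ followed by zeros. Let $Y\subset\C^{2J}$ consist of the coefficient vectors, on $\{x>2r\}$, of those of its solutions which restrict to an element of $\mathcal Y$ and have $b_j=0$ for $j>J$. Define $Z_i$ in the same way from $0^\infty\beta$ and $\mathcal Z_i$, requiring $a_j=0$ for $j>J$. The form \eqref{modeflux} is nonnegative on $Y$ and on each $Z_i$.

Apply Lemma \ref{inv}(ii) with $p=\ell+\ell'$, with $q_{\ell,0}=q$, and with all other couplings between $\alpha$ and $\beta$ equal to zero. Normalize the solution by $\|u\|_\ell=1$, so that $\|u\|_n\le Ce^{\tau|n-\ell|}$. Let $\zeta=\eta(\cdot-\ell+r+1)$ and
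\[
v=(1-\zeta)u+v',\qquad v'=G^+_{\alpha0^\infty}[H,\zeta]u .
\]
Then $v$ is a solution on $\R$ for $\alpha0^\infty$, and $\|v'\|_n\le Ce^{\tau(n-\ell)}$. So $v$ restricts to an element of $\mathcal Y$ and has $b_j=0$ for $j>J$. Its coefficient vector thus lies in $Y$. On $(2r,\ell-r-1)$, the coefficient vector of $v'=v-u$ is $O(e^{-\tau\ell})$, as one sees in the cell $2r$. Therefore the coefficient vector of $U^\ell u$ to the left of the impurity lies within $O(e^{(\kappa_J-\tau)\ell})=o(1)$ of $P^\ell Y$. By the mirror argument, the one to the right lies within $o(1)$ of $P^{-\ell'}Z_i$ as $\ell'\to\infty$.

Write $P=P_{\rm op}P_{\rm cl}$, where the factors act on the open and on the closed modes. As $P_{\rm cl}$ is diagonal and positive, $P_{\rm cl}^\ell Y$ and $P_{\rm cl}^{-\ell'}Z_i$ converge to $P_{\rm cl}$-invariant subspaces $Y^\infty$ and $Z_i^\infty$. Their flux is nonnegative, because $P_{\rm cl}$ preserves \eqref{modeflux}. For a tuple $t$ of nonzero complex numbers indexed by the open modes, let $S_t$ multiply $a_j$ by $t_j$ and $b_j$ by $t_j^{-1}$. By Kronecker's theorem, $P_{\rm op}^{\ell}$ and $P_{\rm op}^{-\ell'}$ accumulate at every $S_t$ with $|t_j|=1$.

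Let $\mathcal C$ be the space of solutions of $H_*u=Eu$ with $a_j^-=b_j^+=0$ for $j>J$, and let $c^\mp\colon\mathcal C\to\C^{2J}$ give the left and right coefficient vectors. An element of $\ker c^-$ lies in $e^{\tau x}L^2$ and hence vanishes, so $\dim\mathcal C<\infty$. Every local limit of the functions $U^\ell u$ as $\ell,\ell'\to\infty$ is a nonzero element of $\mathcal C$. We conclude that for all unimodular $t,t'$,
\begin{equation}\label{incid}
\text{there are $i$ and $0\ne u\in\mathcal C$ with }c^-u\in S_tY^\infty\text{ and }c^+u\in S_{t'}Z_i^\infty .
\end{equation}

\emph{Step 2: complex phases.} For each $i$, \eqref{incid} is a rank condition, so it is Zariski closed in $(t,t')$. The compact torus is Zariski dense in the complex torus. Hence \eqref{incid} holds for all complex $t,t'$.

The eigenvalues $e^{\pm\kappa_j}$ of $P_{\rm cl}$ on the closed modes are simple and different from $1$. So $Y^\infty$ is the sum of a subspace $Y_{\rm op}$ of the open modes and of some coordinate axes of closed modes. Since the flux is nonnegative, $Y^\infty$ contains at most one of the two axes of each closed mode. For the same reason, $Y_{\rm op}$ projects injectively to the $a$-coordinates. Let all $t_j$ be equal and tend to infinity. Then $S_tY_{\rm op}$ converges to a subspace on which every $b_j$ vanishes. The same holds for each $Z_i^\infty$.

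Passing to the limit in \eqref{incid} with unit vectors $u$, we obtain a nonzero $u\in\mathcal C$ as in Lemma \ref{imp}. Here $\mathcal A$ consists of the open modes and of the closed modes whose $a$-axis lies in $Y^\infty$, and $\mathcal B$ consists of the closed modes whose $b$-axis lies in $Z_i^\infty$. This contradicts the choice of $E$.
\end{proof}

\section{Localization}\label{sec3}

We return to the general model \eqref{model}, with arbitrary laws. Fix $a>0$, a bounded interval $I$ and a unit vector $\varphi\in L^2_c$. Let $m_\omega$ be the spectral measure of $H_\omega$ and $\varphi$. Put $\bar m=\E m_\omega$ and $\mathbb Q(d\omega,dE)=\P(d\omega)m_\omega(dE)$. We use the scales
\[
\ell_k=2^k,\qquad\delta_k=e^{-a\ell_k/32},\qquad p_k(E;t)=\P\big(\sigma_{[0,3\ell_k]}(E)<t\sqrt{\delta_k}\big).
\]
The first lemma extracts from regularity all the quantitative information that we need.

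\begin{lemma}\label{BC}
If $E\in\mathcal E_a$, then $\sum_kp_k(E;5)<\infty$.
\end{lemma}

\begin{proof}
The events $\{\sigma_{[4\ell_k,7\ell_k]}(E)<5\sqrt{\delta_k}\}$ have probabilities $p_k(E;5)$ and are independent for large $k$. Almost surely only finitely many of them occur. Now apply the second Borel--Cantelli lemma.
\end{proof}

For an integer $M$, let $\Lambda_k^\pm=\pm[M+\ell_k,M+4\ell_k]$ and $s_k(\omega,z)=\min_\pm\sigma_{\Lambda_k^\pm}(z)$.

\begin{lemma}\label{shells}
For every $\eps>0$ there are $k_0$ and $M$ such that
\[
\mathbb Q\{(\omega,E):E\in I\cap\mathcal E_a,\ s_k(\omega,E)<\delta_k\text{ for some }k\ge k_0\}\le C\eps,
\]
with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{BC} we can choose $k_0$ so large that $\sum_{k\ge k_0}\sqrt{\delta_k}\le\eps$ and that
\[
\mathcal G=\Big\{E\in I\cap\mathcal E_a:\sum_{k\ge k_0}p_k(E;5)\le\eps\Big\}
\]
satisfies $\bar m((I\cap\mathcal E_a)\setminus\mathcal G)\le\eps$. Let $B_k=\{(\omega,E):E\in\mathcal G,\ s_k(\omega,E)<\delta_k\}$. We have to bound $\mathbb Q(\bigcup_{k\ge k_0}B_k)$.

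Let $\mathcal N_k$ be a maximal $\delta_k$-separated subset of $\mathcal G$. For $e\in\mathcal N_k$ put $I_e=[e-\delta_k,e+\delta_k]$ and $A_{k,e}=\{\omega:s_k(\omega,e)<2\delta_k\}$. Then $B_k\subset\bigcup_eA_{k,e}\times I_e$, and
\begin{equation}\label{PA}
\P(A_{k,e})\le2p_k(E;3)\qquad\text{whenever }|E-e|\le\sqrt{\delta_k}.
\end{equation}

\emph{The first three scales.} The event $A_{k,e}$ is independent of the $\omega_n$ with $|n|\le M-r$, while $m_\omega(I_e)$ can be approximated in $L^1$ by functions of finitely many coordinates. So for fixed $k\ge k_0$,
\[
\limsup_{M\to\infty}\mathbb Q(B_k)\le\sum_{e\in\mathcal N_k}2p_k(e;3)\,\bar m(I_e)\le6\eps .
\]
Fix $M$ such that $\mathbb Q(B_k)\le7\eps$ for $k_0\le k\le k_0+2$ and $\varphi$ is supported in $\{|x|<M\}$.

\emph{The later scales.} Let $k\ge k_0+3$. Define $\tilde\omega$ by resampling the $\omega_n$ with $|n|>M+\ell_k/2+r$. Then $\tilde\omega$ has law $\P$ and, for $k_0$ large, is independent of $A_{k,e}$.

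Suppose that $(\omega,E)\in B_k\setminus B_{k-3}$ for some $E\in I_e$, and put $z=e+i\delta_k$. Then $s_{k-3}(\omega,z)\ge\delta_{k-3}-2\delta_k\ge\delta_k$. The function $u=(H_\omega-z)^{-1}\varphi$ has norm at most $\delta_k^{-1}$. By \eqref{int}, its norm in the middle cells of $\Lambda_{k-3}^\pm$ is at most $C\delta_k^{-2}e^{-3a\ell_k/16}=C\delta_k^4$. Cutting $u$ off in these cells gives $\zeta u$ with $\|(H_{\tilde\omega}-z)\zeta u-\varphi\|\le C\delta_k^4$. Hence
\[
m_\omega(I_e)\le2\delta_k\Im\langle\varphi,u\rangle\le2\delta_k\Im\langle\varphi,(H_{\tilde\omega}-z)^{-1}\varphi\rangle+C\delta_k^4 .
\]
Take expectations and sum over the at most $C/\delta_k$ points of $\mathcal N_k$. By independence,
\[
\mathbb Q(B_k\setminus B_{k-3})\le2\int\sum_{e\in\mathcal N_k}\frac{\delta_k^2\,\P(A_{k,e})}{(E-e)^2+\delta_k^2}\,\bar m(dE)+C\delta_k^3 .
\]
The points with $|E-e|>\sqrt{\delta_k}$ contribute at most $C\sqrt{\delta_k}$ to the sum. By \eqref{PA},
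\[
\mathbb Q(B_k\setminus B_{k-3})\le C\int p_k(E;3)\,\mathbf 1\{\dist(E,\mathcal N_k)\le\sqrt{\delta_k}\}\,\bar m(dE)+C\sqrt{\delta_k}.
\]
Suppose $|E-e|\le\sqrt{\delta_{k'}}$ for some $e\in\mathcal N_{k'}$. Then $p_k(E;3)\le p_k(e;5)$ for all $k\le k'$, and $e\in\mathcal G$. So for every $E$, the sum of the integrands over $k$ is at most $\eps$. Summing over $k$ proves the lemma.
\end{proof}

\begin{theorem}\label{loc}
Almost surely, the spectrum of $H_\omega$ is pure point on $\mathcal E$, and all eigenfunctions with eigenvalue in $\mathcal E$ decay exponentially.
\end{theorem}

\begin{proof}
By Lemma \ref{shells}, for $\mathbb Q$-almost every $(\omega,E)$ with $E\in I\cap\mathcal E_a$, there is $M$ such that $s_k(\omega,E)\ge\delta_k$ for all large $k$. Let $u$ be a polynomially bounded solution for such a pair. For $M+\frac32\ell_k\le|n|\le M+3\ell_k$, \eqref{int} gives $\|u\|_n\le\ell_k^C\delta_k^{-1}e^{-a\ell_k/2}$. These ranges cover all large $|n|$, so $u$ decays exponentially.

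By \eqref{HS} and the expansion in generalized eigenfunctions \cite{BdMS03}, a nonzero polynomially bounded solution exists for $m_\omega$-almost every $E$. Thus $m_\omega$-almost every point of $I\cap\mathcal E_a$ is an eigenvalue, and all its eigenfunctions decay exponentially. Let $a\downarrow0$ and $I\uparrow\R$ along sequences, and let $\varphi$ run through a countable total set. Every eigenvalue is an atom of one of the resulting measures $m_\omega$, so the theorem follows.
\end{proof}

It remains to show that the deterministic set $\mathcal N=\R\setminus\mathcal E$ carries no spectral measure.

\begin{proof}[Proof of Theorem \ref{mainA}]
By Theorem \ref{ae}, $\mathcal N$ is a Lebesgue null set. Together with Theorem \ref{loc}, this excludes absolutely continuous spectrum.

Now let $\nu_0$ have an absolutely continuous component, and write $f^{(n)}=f(x-n,y)$. Spectral averaging \cite{KS87,CH94} states the following: if $H$ is self-adjoint, $B\ge0$ is bounded and $\mathcal N$ is null, then $\mathbf 1_{\mathcal N}(H+tB)B^{1/2}=0$ for Lebesgue almost every $t$. Almost surely some $q_{n,0}$ is drawn from the absolutely continuous part of $\nu_0$. So almost surely $f^{(n)}\mathbf 1_{\mathcal N}(H_\omega)=0$ for some $n$.

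Let $v$ lie in the range of $\mathbf 1_{\mathcal N\cap I}(H_\omega)$, with $I$ bounded. Following \cite{JL99}, put $\Psi(t,\cdot)=\cosh(t\sqrt{H_\omega+c})\,v$. It solves the elliptic equation $(-\partial_t^2+H_\omega+c)\Psi=0$ on $\R\times W$ and vanishes where $f^{(n)}>0$. Unique continuation gives $v=0$. Hence $\mathbf 1_{\mathcal N}(H_\omega)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
By Theorem \ref{count}, $\mathcal N$ is countable. So it suffices to show that a fixed $E$ is almost surely not an eigenvalue. By \eqref{growth}, the unit ball of the eigenspace for the norm $\|\cdot\|_0$ is precompact, so the eigenspace has finite dimension. This dimension equals $\sum_n\operatorname{tr}(\chi_n\mathbf 1_{\{E\}}(H_\omega)\chi_n)$. The sum of a nonnegative stationary sequence is almost surely $0$ or $\infty$, so the dimension is $0$.
\end{proof}

\begin{remark}
\begin{itemize}
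\item[(i)] Let $d=2$, let $V_0$ depend on $y$ only, and let the $f_j$ be indicators of rectangles $(0,1)\times D_j$. Shifting $\nu_j$ then only changes $V_0(y)$. For this model Theorem \ref{mainB} therefore covers all nondegenerate compactly supported laws.
\item[(ii)] We have not proved dynamical localization, nor localization for purely singular laws when $d\ge3$. For the latter, by Theorem \ref{loc}, it would suffice to show that the averaged spectral measures $\bar m$ are concentrated on regular energies.
\end{itemize}
\end{remark}

\begin{thebibliography}{AENSS06}

\bibitem[AENSS06]{AENSS06} M.~Aizenman, A.~Elgart, S.~Naboko, J.~Schenker, and G.~Stolz. Moment analysis for localization in random Schr\"odinger operators. {\em Invent. Math.}, 163, 2006.

\bibitem[AV10]{AV10} A.~Avila and M.~Viana. Extremal Lyapunov exponents: an invariance principle and applications. {\em Invent. Math.}, 181, 2010.

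\bibitem[BdMS03]{BdMS03} A.~Boutet de Monvel and P.~Stollmann. Eigenfunction expansions for generators of Dirichlet forms. {\em J. Reine Angew. Math.}, 561, 2003.

\bibitem[BK05]{BK05} J.~Bourgain and C.~Kenig. On localization in the continuous Anderson--Bernoulli model in higher dimension. {\em Invent. Math.}, 161, 2005.

\bibitem[Bou09]{Bou09} H.~Boumaza. Localization for a matrix-valued Anderson model. {\em Math. Phys. Anal. Geom.}, 12, 2009.

\bibitem[Bou23]{Bou23} H.~Boumaza. Localization for random quasi-one-dimensional models. {\em J. Math. Phys.}, 64, 2023.

\bibitem[BV11]{BV11} D.~Borisov and I.~Veseli\'c. Low lying spectrum of weak-disorder quantum waveguides. {\em J. Stat. Phys.}, 142, 2011.

\bibitem[CH94]{CH94} J.-M.~Combes and P.~D.~Hislop. Localization for some continuous, random Hamiltonians in $d$-dimensions. {\em J. Funct. Anal.}, 124, 1994.

\bibitem[CKM87]{CKM87} R.~Carmona, A.~Klein, and F.~Martinelli. Anderson localization for Bernoulli and other singular potentials. {\em Comm. Math. Phys.}, 108, 1987.

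\bibitem[DSS02]{DSS02} D.~Damanik, R.~Sims, and G.~Stolz. Localization for one-dimensional, continuum, Bernoulli--Anderson models. {\em Duke Math. J.}, 114, 2002.

\bibitem[FS83]{FS83} J.~Fr\"ohlich and T.~Spencer. Absence of diffusion in the Anderson tight binding model for large disorder or low energy. {\em Comm. Math. Phys.}, 88, 1983.

\bibitem[Fur63]{Fur63} H.~Furstenberg. Noncommuting random products. {\em Trans. Amer. Math. Soc.}, 108, 1963.

\bibitem[GK13]{GK13} F.~Germinet and A.~Klein. A comprehensive proof of localization for continuous Anderson models with singular random potentials. {\em J. Eur. Math. Soc.}, 15, 2013.

\bibitem[GM89]{GM89} I.~Ya.~Goldsheid and G.~A.~Margulis. Lyapunov indices of a product of random matrices. {\em Russian Math. Surveys}, 44, 1989.

\bibitem[GMP77]{GMP77} I.~Ya.~Goldsheid, S.~A.~Molchanov, and L.~A.~Pastur. A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator. {\em Funct. Anal. Appl.}, 11, 1977.

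\bibitem[GTQ14]{GTQ14} C.~Gonz\'alez-Tokman and A.~Quas. A semi-invertible operator Oseledets theorem. {\em Ergodic Theory Dynam. Systems}, 34, 2014.

\bibitem[GVR19]{GVR19} M.~Ghani Varzaneh and S.~Riedel. Oseledets splitting and invariant manifolds on fields of Banach spaces. arXiv preprint, December 2019.

\bibitem[GVRS19]{GVRS19} M.~Ghani Varzaneh, S.~Riedel, and M.~Scheutzow. A dynamical theory for singular stochastic delay differential equations I. arXiv:1903.01172, 2019.

\bibitem[JL99]{JL99} D.~Jerison and G.~Lebeau. Nodal sets of sums of eigenfunctions. In {\em Harmonic analysis and partial differential equations}. Univ. Chicago Press, 1999.

\bibitem[JZ19]{JZ19} S.~Jitomirskaya and X.~Zhu. Large deviations of the Lyapunov exponent and localization for the 1D Anderson model. {\em Comm. Math. Phys.}, 370, 2019.

\bibitem[Kat95]{Kat95} T.~Kato. {\em Perturbation theory for linear operators}. Springer, 1995.

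\bibitem[Kir82]{Kir82} K.~Kirchg\"assner. Wave-solutions of reversible systems and applications. {\em J. Differential Equations}, 45, 1982.

\bibitem[KLS90]{KLS90} A.~Klein, J.~Lacroix, and A.~Speis. Localization for the Anderson model on a strip with singular potentials. {\em J. Funct. Anal.}, 94, 1990.

\bibitem[KlS00]{KlS00} F.~Kleespies and P.~Stollmann. Lifshitz asymptotics and localization for random quantum waveguides. {\em Rev. Math. Phys.}, 12, 2000.

\bibitem[KS87]{KS87} S.~Kotani and B.~Simon. Localization in general one-dimensional random systems. II. {\em Comm. Math. Phys.}, 112, 1987.

\bibitem[KS88]{KS88} S.~Kotani and B.~Simon. Stochastic Schr\"odinger operators and Jacobi matrices on the strip. {\em Comm. Math. Phys.}, 119, 1988.

\bibitem[Led86]{Led86} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In {\em Lyapunov exponents}, Lecture Notes in Math. 1186. Springer, 1986.

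\bibitem[MS22]{MS22} D.~Macera and S.~Sodin. Anderson localisation for quasi-one-dimensional random operators. {\em Ann. Henri Poincar\'e}, 23, 2022.

\end{thebibliography}
\end{document}
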